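\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hb}{\mathbb H}
\newcommand{\sA}{\mathsf A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\dist}{dist}
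\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Inverse problems for systems with two wave speeds]{The Gel'fand and fractional Calder\'on problems for systems with two wave speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R30, 35B60, 35R11, 58J45, 74B05}

\begin{abstract}
We solve Gel'fand's inverse problem for three classes of self-adjoint elliptic systems with two wave speeds. The heat or wave kernel on an arbitrarily small open set determines the underlying complete manifold, the vector bundle and the full operator, with no assumption on the rays. The classes are all systems of Lam\'e type, including those whose two wave metrics are not conformal; all systems with conformal wave metrics in dimension at least three; and pairs of scalar equations with nested wave cones whose coupling potential has no zero of infinite order. We deduce that, for every $s\in(0,1)$, exterior measurements for the fractional parabolic system $(\p_t+A)^su=Vu$ determine the manifold, the system $A$ and a bounded matrix potential $V(x,t)$. We also prove unique continuation across non-characteristic hypersurfaces for every two-speed system, with arbitrary lower order terms.
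\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Let $(M,g)$ be a connected Riemannian manifold without boundary, of dimension $n\ge2$, and let $\rho,\lambda,\mu$ be smooth functions on $M$ with
\begin{equation}\label{convex}
\rho>0,\qquad \mu>0,\qquad n\lambda+2\mu>0 .
\end{equation}
The corresponding Lam\'e operator acts on vector fields by
\begin{equation}\label{lame}
\mathbb Lu=\rho^{-1}\Div\big(\lambda(\Div u)g+2\mu\Def u\big),\qquad \Def u=\tfrac12\mathcal L_ug .
\end{equation}
The principal symbol of $-\mathbb L$ has two eigenvalues, $\mu|\xi|^2/\rho$ and $(\lambda+2\mu)|\xi|^2/\rho$. They govern shear and pressure waves.

For constant coefficients in $\R^n$, Banerjee and Senapati \cite{BS} introduced the powers $(\p_t-\mathbb L)^s$, developed their extension problem, and studied unique continuation for $s\ge1/2$. They stressed that nonlocal systems are more delicate in this respect than scalar equations. In the scalar theory, a principal use of unique continuation is the fractional Calder\'on problem \cite{GSU,LLR,BS2}. When the geometry is unknown, that problem is solved by recovering the heat kernel on the observation set \cite{FGKU} and then applying the boundary control method \cite{Be,BK}. The second step needs a single speed of propagation, so it does not apply to \eqref{lame}. In this paper we replace it by an argument that works with two speeds, in the following setting.

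\begin{definition}\label{def}
A \emph{two-speed system} $(M,E,A)$ consists of a connected manifold $M$ without boundary, of dimension $n\ge2$ and with a smooth positive density, a Hermitian vector bundle $E\to M$, and a formally self-adjoint second order differential operator $A$ on $E$ with smooth coefficients. We require that for $\xi\ne0$ the principal symbol $\sA(x,\xi)$ have exactly two eigenvalues
\[
|\xi|_S^2<|\xi|_P^2,
\]
which are the dual norms, squared, of two Riemannian metrics $g_S,g_P$. We also assume that $g_P$ is complete and that $A\ge0$ on $C_c^\infty$, and we identify $A$ with its Friedrichs extension.
\end{definition}

Two such systems \emph{share} $W$ if $W$ is a nonempty open subset of both $M_1$ and $M_2$ over which the Hermitian bundles and the densities coincide. They are then called \emph{equivalent} if there are a diffeomorphism $\Psi:M_1\to M_2$ and a smooth bundle isomorphism $J:E_1\to E_2$ covering $\Psi$, both equal to the identity over $W$, such that $u\mapsto (Ju)\circ\Psi^{-1}$ is unitary and carries $A_1$ to $A_2$. Such a $\Psi$ is an isometry for both wave metrics.

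\subsection{Main results}
We work under any one of the following hypotheses.
\begin{enumerate}
\item[(L)] $A_1$ is of \emph{Lam\'e type}: $E_1=TM_1\otimes\C$ with the Hermitian structure of a Riemannian metric, and the line spanned by $\xi^\sharp$ is one of the two eigenspaces of $\sA_1(x,\xi)$. The system $A_2$ is arbitrary.
\item[(I)] $n\ge3$, and in each system $g_S$ and $g_P$ are conformal. The ranks and the polarizations are arbitrary.
\item[(C)] $E_j=M_j\times\C^2$ and $A_j=\left(\begin{smallmatrix}A_{S,j}&q_j\\ \bar q_j&A_{P,j}\end{smallmatrix}\right)$, where $A_{a,j}$ is a scalar operator with principal symbol $|\xi|_{a,j}^2$ and $q_j$ is a function. Moreover $q_1$ has no zero of infinite order.
\end{enumerate}
In (L) and (I) the lower order terms are arbitrary. In (L) and (C) the two metrics need not be conformal. For instance, (L) contains elasticity with a residual stress $\mathsf R$, where $|\xi|_S^2=\rho^{-1}(\mu|\xi|^2+\mathsf R(\xi,\xi))$ and $|\xi|_P^2=|\xi|_S^2+\rho^{-1}(\lambda+\mu)|\xi|^2$.

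\begin{thrm}\label{main}
Let two two-speed systems share $W$ and satisfy {\rm(L)}, {\rm(I)} or {\rm(C)}. If
\begin{equation}\label{data}
e^{-tA_1}f=e^{-tA_2}f\quad\text{in }W,\qquad\text{for all }t>0\text{ and }f\in C_c^\infty(W),
\end{equation}
then the systems are equivalent.
\end{thrm}

By \eqref{kannai} below, \eqref{data} holds if the source-to-solution maps of the wave equations $(\p_t^2+A_j)u=F$ agree on $W\times(0,\infty)$. So Theorem \ref{main} solves Gel'fand's problem for these systems. The topology of $M$ is among the unknowns, and the rays may be trapped or have conjugate points. Some hypothesis on the system is necessary: in case (C) the conclusion fails whenever the coupling vanishes on an open set disjoint from $W$, see Remark \ref{sharp}.

For the operator \eqref{lame} no gauge remains except isometries.

\begin{cor}\label{corlame}
Let $A_j=-\mathbb L_j$ on $L^2(\rho_j\,dV_{g_j})$, where $(M_j,g_j,\rho_j,\lambda_j,\mu_j)$ satisfy \eqref{convex} and the metrics $\rho_jg_j/(\lambda_j+2\mu_j)$ are complete. Suppose that $g_1=g_2$ and $\rho_1=\rho_2$ on a common nonempty open set $W$, and that \eqref{data} holds. Then there is an isometry $\Psi:(M_1,g_1)\to(M_2,g_2)$ fixing $W$ pointwise such that $(\rho_1,\lambda_1,\mu_1)=(\rho_2,\lambda_2,\mu_2)\circ\Psi$.
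\end{cor}

We turn to the nonlocal problem. Fix $s\in(0,1)$ and $0<T<\infty$, and let $\Hb=\p_t+A$. For a section $u\in L^2(M\times(0,T))$, extended by zero to $t<0$, define the distribution
\begin{equation}\label{bal}
\Hb^su(t)=\frac1{\Gamma(-s)}\int_0^\infty\big(e^{-\tau A}u(t-\tau)-u(t)\big)\frac{d\tau}{\tau^{1+s}} .
\end{equation}
Under the Laplace transform in $t$ this is the multiplier $(z+A)^s$. Let $\Om\subset M\setminus W$ be open, and let $V$ be a bounded measurable endomorphism of $E$ over $\Om_T=\Om\times(0,T)$. For $f\in C_c^\infty(W\times(0,T))$ the problem
\begin{equation}\label{ext}
\Hb^su=Vu\ \text{ in }\Om_T,\qquad u=f\ \text{ in }(M\setminus\Om)\times(0,T)
\end{equation}
has a unique energy solution $u^f$, see Section \ref{s:frac}. The exterior Dirichlet-to-Neumann map is $\Lambda f=\Hb^su^f|_{W\times(0,T)}$.

\begin{thrm}\label{frac}
Let two two-speed systems share $W$ and satisfy {\rm(L)}, {\rm(I)} or {\rm(C)}, and assume that the differential operators $A_1,A_2$ coincide in $W$. Let $\Lambda_j$ correspond to $(A_j,\Om_j,V_j)$. If $\Lambda_1=\Lambda_2$, then the systems are equivalent. Moreover $\Psi(\Om_1)=\Om_2$ up to a null set, and $J$ conjugates $V_1$ to $V_2$ almost everywhere. For Lam\'e operators the conclusion of Corollary \ref{corlame} holds.
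\end{thrm}

The proofs use the following unique continuation theorem, which needs none of (L), (I), (C).

\begin{thrm}\label{ucp}
Let $(M,E,A)$ be a two-speed system.
\begin{enumerate}[\rm(i)]
\item Let $u$ be a smooth solution of $(\p_t^2+A)u=0$ near a point. Suppose that $u$ vanishes on one side of a smooth hypersurface through that point, whose conormal $(\tau,\xi)$ there satisfies $|\tau|\neq|\xi|_S$ and $|\tau|\ne|\xi|_P$. Then $u$ vanishes near the point.
\item Let $s\in(0,1)$ and let $W\subset M$ be open and nonempty. If $u\in L^2(M\times(0,T))$ and $u=\Hb^su=0$ in $W\times(0,T)$, then $u=0$.
\end{enumerate}
\end{thrm}

To put these results in context, recall that the scalar Gel'fand problem was solved by Belishev and Kurylev \cite{BK}, in combination with Tataru's unique continuation theorem \cite{Ta}. Interior data on complete manifolds are treated in \cite{HLOS}. The method extends to systems with one speed, such as Maxwell's equations with scalar impedance \cite{KLS} and connection Laplacians \cite{KOP}. With two speeds, waves spread at the fast speed while unique continuation is guaranteed only at the slow one. The reachable states then no longer single out subdomains. See \cite{BL} for the Lam\'e system, \cite{BBI} for one space dimension, and \cite{Yi} for recent work on multi-velocity systems.

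Elastic wave speeds have been recovered by microlocal methods under simplicity or convex foliation hypotheses \cite{Ra,HU,SUV}. Very recently, the static isotropic problem in a domain of $\R^3$ with full boundary data was solved in \cite{OA1} and \cite{DD}, and \cite{DDDZ} treats fixed frequency and finite time data in that setting. These three papers are the closest to Corollary \ref{corlame}; they concern a known Euclidean domain. The scalar anisotropic Calder\'on problem from one boundary patch is the subject of \cite{OA2}. On the nonlocal side, \cite{LLU} recovers leading coefficients of scalar fractional parabolic operators, and \cite{FKU} recovers a closed manifold together with a potential from the fractional Laplacian. We know of no earlier theorem that determines an unknown manifold, or two non-conformal wave metrics, from a coupled two-speed system without hypotheses on the rays.

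Theorem \ref{ucp}(i) was known for principally diagonal systems and for the isotropic Lam\'e system \cite{EINT,Bel}; see also \cite{HLLO}. For stationary systems with Lam\'e principal part see \cite{We}. Our proof composes two of Tataru's estimates, as is classical for products of elliptic operators. The passage from the nonlocal data to the heat kernel adapts the moment argument of \cite{FGKU}, in the form given in \cite{FKU}.

The main new ideas are in the proof of Theorem \ref{main}. The data give a unitary operator $U$ with $UA_1=A_2U$, and we must show that $U$ is induced by a diffeomorphism. We study the support $Z\subset M_2\times M_1$ of its Schwartz kernel.
\begin{itemize}
\item Every exterior conormal $(\xi,\eta)$ of $Z$ satisfies $|\xi|_{a,2}=|\eta|_{b,1}$ for some $a,b\in\{S,P\}$.
\item The mixed cases $a\ne b$ are the obstruction specific to two speeds. Near the edge of the region where $U$ is already known, we exclude them by a connectedness argument. This uses $n\ge2$.
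\item Once they are excluded, the thickness of $Z$ is at most a small multiple of the difference between the wave metrics. Conversely, the first moments of the kernel bound that difference by the thickness. An iteration shows that both vanish.
\end{itemize}
The arguments are qualitative and use smoothness of the coefficients. We do not treat boundary measurements, or systems with three or more speeds.

Section \ref{s:n} fixes notation and recalls Tataru's estimate. Theorem \ref{ucp} is proved in Sections \ref{s:uc} and \ref{s:frac}. Section \ref{s:U} constructs $U$ and finds the conormals of $Z$. Section \ref{s:loc} contains the local argument, and Section \ref{s:pf} completes the proofs.

\section{Notations and Preliminaries}\label{s:n}

The letters $a,b$ range over $\{S,P\}$, and $j\in\{1,2\}$ labels the system. We write $\ell_a(x,\xi)=|\xi|_a^2$ for the eigenvalues of $\sA$, $\Pi_a$ for its spectral projections, and $N_a$ for their ranks, which are constant. In a chart, $|\cdot|$ is the Euclidean norm, $B(z,\vr)$ is a Euclidean ball, and $B_\vr=B(0,\vr)$. For an open set $O$, the space $L^2(O)$ consists of the sections that vanish a.e.\ outside $O$.

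If $f$ lies in the domain of every power of $A$, then by elliptic regularity $\cos(t\sqrt A)f$ is a smooth solution of $(\p_t^2+A)u=0$. The spectral theorem gives
\begin{equation}\label{kannai}
e^{-\tau A}=(4\pi\tau)^{-1/2}\int_\R e^{-t^2/4\tau}\cos(t\sqrt A)\,dt .
\end{equation}
We denote by $\Char$ the closed set of covectors $(\tau,\xi)$ such that $|\tau|=|\xi|_a$ for some $a$. It includes the zero section.

For a closed subset $Z$ of a manifold, let $\cN(Z)$ be the closure of the set of pairs $(p,d\psi(p))$, where $\psi$ is real and smooth and $\psi|_Z$ has a local maximum at $p\in Z$. Apart from zero covectors, this is the closure of the exterior normal set of \cite[Section 8.5]{H1}.

\begin{lemma}\label{approx}
Let $Z\subset\R^d$ be closed and let $\psi$ be smooth near $p$. Suppose that $p_k\in Z$, $p_k\to p$, $\vr_k\to0^+$, and
\[
\sup_{Z\cap\overline B(p_k,\vr_k)}\psi\le\psi(p_k)+o(\vr_k).
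\]
Then $(p,d\psi(p))\in\cN(Z)$.
\end{lemma}

\begin{proof}
Bound the error by $\ve_k\vr_k$ with $0<\ve_k\to0$. The function $\psi-2\ve_k|\cdot-p_k|^2/\vr_k$ attains its maximum over $Z\cap\overline B(p_k,\vr_k)$ inside the ball. Its differential at that point tends to $d\psi(p)$.
\end{proof}

Next we recall Tataru's estimate. Write $z=(t,x)$. Given $\zeta\in\R^{1+n}$ and $\gamma,\ve,k>0$, put
\begin{equation}\label{weight}
\phi(z)=\zeta\cdot z+\gamma(\zeta\cdot z)^2-|z|^2,\qquad Q_k=e^{-\ve D_t^2/2k}e^{k\phi},\qquad \|v\|_{1,k}=k\|v\|+\|\nabla_zv\|,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\R^{1+n})$.

\begin{prop}[\cite{Ta,H2}]\label{tataru}
Let $(g_0^{il})$ be a constant positive definite matrix, and let $\zeta$ be non-characteristic for $\p_t^2-g_0^{il}\p_i\p_l$. Take $\gamma$ sufficiently large and then $\ve$ sufficiently small.
\begin{enumerate}[\rm(i)]
\item There are $r_0,d,C,k_0>0$ such that
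\[
k^{1/2}\|Q_kw\|_{1,k}\le C\|Q_k\Box w\|+Ce^{-dk}\|e^{k\phi}w\|_{1,k}
\]
for $k\ge k_0$, for $w\in C_c^\infty(\{|z|<r_0\})$, and for every $\Box=\p_t^2-g^{il}(x)\p_i\p_l$ with $g$ in a fixed $C^\infty$ neighborhood of $g_0$ on the unit ball.
\item If $w\in C_c^\infty$ and $\|Q_kw\|=O(e^{-\delta k})$ as $k\to\infty$, then $\phi\le-\delta$ on $\supp w$.
\end{enumerate}
\end{prop}

The constants in (i) are uniform in $g$ because they come from G\aa rding's inequality for a strictly positive symbol. Their dependence on the coefficients is made explicit in \cite{BKL}.

\section{Unique continuation for systems with two speeds}\label{s:uc}

\begin{proof}[Proof of Theorem \ref{ucp}(i)]
\emph{Step 1: A fourth order equation.} Work in a chart and a frame, with the given point at the origin. Let $u=0$ on $\{\psi>0\}$, where $\psi(0)=0$ and $d\psi(0)=\zeta\notin\Char$. Put
\[
\Box_a=\p_t^2-g_a^{il}\p_i\p_l,\qquad \tilde A=-(g_S^{il}+g_P^{il})\p_i\p_l-A .
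\]
Since $(\sA-\ell_S)(\sA-\ell_P)=0$, the operator $(\p_t^2+\tilde A)(\p_t^2+A)$ has principal symbol $(\ell_S-\tau^2)(\ell_P-\tau^2)I$. Hence $\Box_S\Box_Pu=\mathcal Pu$, where $\mathcal P$ is a third order matrix operator with coefficients independent of $t$.

Replace $u(z)$ by $u(\vr z)$ with $\vr$ small, keeping the notation. The coefficients of $\Box_a$ now tend to constants in $C^\infty$ as $\vr\to0$, and those of $\mathcal P$ are $O(\vr)$. Fix $\gamma,\ve,r_0$ so that Proposition \ref{tataru} applies to both $\Box_S$ and $\Box_P$ for all small $\vr$. We may assume $r_0\le1/2$ and $\gamma|\zeta|r_0\le1$.

\emph{Step 2: The Carleman estimate.} Let $w\in C_c^\infty(\{|z|<r_0\})$, with $\phi\le0$ on $\supp w$. Write $Q=Q_k$ and
\[
[w]_l=\sum_{|\alpha|\le l}k^{l-|\alpha|}\|Q\p_z^\alpha w\| .
\]
In this step $X\lesssim Y$ means $X\le CY+Ce^{-dk}\|w\|_{H^4}$ for large $k$, with $C,d>0$ independent of $k,w,\vr$.

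Splitting the time frequencies at size $k$ gives $\|\p_tQw\|\lesssim k\|Qw\|$. The Gaussian decay of the kernel of $e^{-\ve D_t^2/2k}$ gives $\|tQw\|\lesssim\|Qw\|$. Since $Q(tw)=(t+\ve k^{-1}\p_t)Qw$, it follows that $\|Q(\vf w)\|\lesssim\|Qw\|$ for each affine function $\vf$. Now $\p_iQw=Q\p_iw+kQ(\p_i\phi\,w)$ for each variable $z_i$, and $\p_i\phi$ is affine. Therefore
\begin{equation}\label{commute}
\|\p^\alpha Qw-Q\p^\alpha w\|\lesssim k[w]_{|\alpha|-1}\quad(|\alpha|=1,2),\qquad \|Q\p_t\p_iw\|\lesssim k[w]_1 .
\end{equation}
Proposition \ref{tataru}(i) thus yields
\begin{equation}\label{c1}
k^{1/2}[w]_1\lesssim\|Q\Box_aw\| .
\end{equation}
Apply the $H^2$ estimate for the elliptic operator $g_a^{il}\p_i\p_l$ to $Qw$ at each time. Together with \eqref{commute} and \eqref{c1}, it gives
\begin{equation}\label{c2}
[w]_2\lesssim\|Q\Box_aw\|+k[w]_1\lesssim k^{1/2}\|Q\Box_aw\| .
\end{equation}
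We use \eqref{c2} with $a=P$ for $w$ and for each $\p_iw$, noting that $\|Q[\Box_P,\p_i]w\|\le C[w]_2$. Then we use \eqref{c1} with $a=S$ for $\Box_Pw$. The result is
\[
[w]_3\le k[w]_2+\sum_i[\p_iw]_2\lesssim k^{1/2}[\Box_Pw]_1\lesssim\|Q\Box_S\Box_Pw\| .
\]
The coefficients of $\mathcal P$ commute with $Q$, so $\|Q\mathcal Pw\|\le C\vr[w]_3$. For small $\vr$ this term is absorbed, and
\begin{equation}\label{c3}
[w]_3\lesssim\|Q(\Box_S\Box_P-\mathcal P)w\| .
\end{equation}

\emph{Step 3: Conclusion.} On $\supp u\cap\{|z|<r_0\}$ we have $\zeta\cdot z\le C\vr|z|^2$. Hence $\phi\le-|z|^2/2$ there if $\vr$ is small. Apply \eqref{c3} to $w=\chi u$, where $\chi$ is a cutoff equal to $1$ near $0$. On the support of $(\Box_S\Box_P-\mathcal P)w$ the weight $\phi$ is bounded above by a negative constant. So $\|Q_kw\|=O(e^{-\delta k})$ for some $\delta>0$, and Proposition \ref{tataru}(ii) shows that $u=0$ near $0$.
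\end{proof}

Equivalently, every smooth solution of $(\p_t^2+A)u=0$ satisfies
\begin{equation}\label{holm}
\cN(\supp u)\subset\Char .
\end{equation}

\begin{lemma}\label{cones}
Let $u$ be a smooth solution in $\R\times B(z,\vr)$, in a chart where $c_*|\xi|\le|\xi|_S\le|\xi|_P\le c^*|\xi|$.
\begin{enumerate}[\rm(a)]
\item If $u=\p_tu=0$ at $t=0$, then $u=0$ for $|x-z|+c^*|t|<\vr$.
\item If $u$ vanishes near $(-\vr/c_*,\vr/c_*)\times\{z\}$, then $u=0$ for $|x-z|+c_*|t|<\vr$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\mathbf 1_{t>0}u$ is a smooth solution. Let $\psi=(|x-z|^2+\ve^2)^{1/2}+c^*t$. If the support met $\{\psi<\vr\}$, then $\psi$ would attain a minimum on it. But $d\psi\notin\Char$, which contradicts \eqref{holm}. Let $\ve\to0$, and then reverse time.

(b) Argue in the same way with $u$ and $\psi=|x-z|+c_*(t^2+\ve^2)^{1/2}$. At a minimum point $x\ne z$, so $d\psi=(\tau,\xi)$ satisfies $|\tau|<c_*\le|\xi|_S$.
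\end{proof}

\begin{lemma}\label{cyclic}
If $h\in L^2(M)$ and $e^{-\tau A}h=0$ in $W$ for all $\tau>0$, then $h=0$.
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(W)$, the spectral measure of $A$ associated with the pair $h,f$ has zero Laplace transform, so it vanishes. Thus the smooth solution $u=\cos(t\sqrt A)e^{-A}h$ vanishes in $\R\times W$. By Lemma \ref{cones}(b) and translation in time, the set of points near which $u$ vanishes for all times is open and closed. Hence $e^{-A}h=0$, and so $h=0$.
\end{proof}

\section{The fractional powers and the exterior problem}\label{s:frac}

We first solve \eqref{ext}. Let $\mathcal V$ be the closure of $C_c^\infty(\Om)$ in the domain of $A^{s/2}$. For $\re z>0$ the form $((z+A)^sv,\vf)$ is bounded on $\mathcal V$, and
\[
\re((z+A)^sv,v)\ge\cos(\pi s/2)\,\big\||z+A|^{s/2}v\big\|^2 .
\]
The Lax--Milgram lemma gives a solution operator $\mathcal G(z):L^2(\Om)\to\mathcal V$. It is holomorphic in $z$, and its norm on $L^2(\Om)$ is at most $C|z|^{-s}$. By the Paley--Wiener theorem, this Laplace multiplier defines a causal operator $\mathcal G$ on $L^2(\Om_T)$, whose norm with respect to the weight $e^{-2\gamma t}$ is at most $C\gamma^{-s}$ for each $\gamma>0$. By an energy solution of \eqref{ext} we mean $u=f+v$ with $v\in L^2(\Om_T)$ and $v=\mathcal G(Vv-\Hb^sf|_{\Om_T})$. Taking $\gamma$ large and summing a Neumann series, we find that there is exactly one:
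\begin{equation}\label{sol}
u^f=f-\mathcal S(\Hb^sf|_{\Om_T}),\qquad \mathcal S=\mathcal G(I-V\mathcal G)^{-1}.
\end{equation}
The operator $\mathcal S$ is bounded and causal on $L^2(\Om_T)$. Its range is dense, because $\mathcal G(\Hb^s\vf|_{\Om_T})=\vf$ for $\vf\in C_c^\infty(\Om_T)$.

The next lemma is the parabolic form of the comparison principle in \cite{FGKU,FKU}.

\begin{lemma}\label{compare}
Let two two-speed systems share $W$, with $A_1=A_2$ in $W$. Suppose that $u_j\in L^2(M_j\times(0,T))$ satisfy $u_1=u_2$ and $\Hb_1^su_1=\Hb_2^su_2$ in $W\times(0,T)$. Then for a.e.\ $t\in(0,T)$,
\[
e^{-\tau A_1}u_1(t)=e^{-\tau A_2}u_2(t)\quad\text{in }W\text{ for all }\tau>0 .
\]
\end{lemma}

\begin{proof}
For $\vf\in C_c^\infty(W\times(0,T))$ put
\[
F_\vf(\tau)=\int_0^T\Big[\big(u_1(t),e^{-\tau A_1}\vf(t+\tau)\big)-\big(u_2(t),e^{-\tau A_2}\vf(t+\tau)\big)\Big]dt .
\]
This function is smooth on $[0,\infty)$ and vanishes for $\tau\ge T$. Moreover $F_\vf'=F_{(\p_t-A_1)\vf}$.

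Choose $\chi\in C_c^\infty(W)$ equal to $1$ near the spatial support of $\vf$. By Lemma \ref{cones}(a) there is $\sigma_0>0$ such that $\chi\cos(\sigma\sqrt{A_1})\vf(t)$ solves the wave equation for $|\sigma|<\sigma_0$. It is compactly supported in $W$, so by uniqueness it equals $\cos(\sigma\sqrt{A_j})\vf(t)$ for both $j$. As $u_1=u_2$ in $W$, formula \eqref{kannai} now gives $|F_\vf(\tau)|\le Ce^{-c/\tau}$ with $c>0$. The same bound holds for the derivatives of $F_\vf$.

The hypothesis says that $\int_0^\infty F_\vf\,\tau^{-1-s}d\tau=0$ for all $\vf$. Replace $\vf$ by $(\p_t-A_1)^k\vf$ and integrate by parts. This gives $\int_0^\infty F_\vf\,\tau^{-1-s-k}d\tau=0$ for all $k\ge0$. So the function $\int_0^\infty e^{z/\tau}F_\vf(\tau)\tau^{-1-s}d\tau$, which is holomorphic for $\re z<c$, vanishes identically. Hence $F_\vf=0$.

Using countably many $\tau$ and $\vf$, we obtain the assertion for a.e.\ $t$ and all $\tau\in(0,T-t)$. It extends to all $\tau>0$ by analyticity.
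\end{proof}

\begin{proof}[Proof of Theorem \ref{ucp}(ii)]
Apply Lemma \ref{compare} with equal systems and $u_2=0$, and then Lemma \ref{cyclic}.
\end{proof}

\begin{lemma}\label{runge}
The sections $u^f|_{\Om_T}$ with $f\in C_c^\infty(W\times(0,T))$ are dense in $L^2(\Om_T)$.
\end{lemma}

\begin{proof}
By \eqref{sol} it suffices to show that the sections $\Hb^sf|_{\Om_T}$ are dense. Let $w\in L^2(\Om_T)$ be orthogonal to all of them, and put $\check w(t)=w(T-t)$. Then \eqref{bal} shows that $\Hb^s\check w=0$ in $W\times(0,T)$. Also $\check w=0$ there. So $w=0$ by Theorem \ref{ucp}(ii).
\end{proof}

\section{The intertwining operator and its support}\label{s:U}

In this section and the next, two systems share $W$ and \eqref{data} holds.

\begin{lemma}\label{unitary}
There is a unique unitary operator $U:L^2(M_1)\to L^2(M_2)$ such that $UA_1=A_2U$ and $Uf=f$ for $f\in L^2(W)$. Both $U$ and $U^*$ map $C_c^\infty$ into $C^\infty$.
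\end{lemma}

\begin{proof}
For $f,h\in C_c^\infty(W)$ and $t,t'\ge0$, the number
$(e^{-tA_j}f,e^{-t'A_j}h)=(e^{-(t+t')A_j}f,h)$
does not depend on $j$. Hence $\sum e^{-t_kA_1}f_k\mapsto\sum e^{-t_kA_2}f_k$, with $f_k\in C_c^\infty(W)$, is a well defined isometry. Its domain and range are dense by Lemma \ref{cyclic}. Its closure $U$ intertwines the semigroups, and hence their generators. Any operator with the stated properties must act in this way. Finally, $U$ and $U^*$ preserve the domains of all powers of the operators.
\end{proof}

Let $Z\subset M_2\times M_1$ be the support of the Schwartz kernel of $U$. Its points are written $(x,y)$, with $x\in M_2$ and $y\in M_1$.

\begin{prop}\label{normal}
If $(x,y;\xi,\eta)\in\cN(Z)$, then $|\xi|_{a,2}=|\eta|_{b,1}$ for some $a,b\in\{S,P\}$.
\end{prop}

\begin{proof}
Let $F(t)=\cos(t\sqrt{A_2})U=U\cos(t\sqrt{A_1})$, and let $\tilde Z\subset\R\times M_2\times M_1$ be the support of its kernel. This set is symmetric in $t$. For test sections $f,h$, the sections $F(t)f$ and $F(t)^*h$ are smooth solutions of the wave equations for $A_2$ and $A_1$ respectively.

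\emph{Step 1: If $(\tau,\xi,\eta)\in\cN(\tilde Z)$, then $(\tau,\xi)\in\Char_2$ and $(\tau,\eta)\in\Char_1$.} By symmetry we prove the first assertion only. Write $z=(t,x)$. Suppose that $\psi|_{\tilde Z}$ has the local maximum $0$ at $(z_0,y_0)$, and that $d_z\psi(z_0,y_0)\notin\Char_2$. Put $\psi_0(z)=\psi(z,y_0)-|z-z_0|^2$. Fix a small ball $\mathcal B=\overline B(z_0,\vr)$ on which $d\psi_0\notin\Char_2$.

If $f$ is supported in $B(y_0,\ve)$, then $\psi_0\le C\ve-|z-z_0|^2$ on $\mathcal B\cap\supp F(\cdot)f$. Take $C\ve<\vr^2/2$. If this set met $\{\psi_0>-\vr^2/2\}$, the maximum of $\psi_0$ over it would be attained inside $\mathcal B$, contrary to \eqref{holm}. So $F(\cdot)f$ vanishes in a neighborhood of $z_0$ that is independent of $f$. This contradicts $(z_0,y_0)\in\tilde Z$.

\emph{Step 2.} If $Z$ does not meet $\overline B(x,\vr)\times\{y\}$, then $Uf=0$ in $B(x,\vr)$ for all $f$ supported near $y$. By Lemma \ref{cones}(a), $(t,x,y)\notin\tilde Z$ for $c^*|t|<\vr$. Thus, locally and for small $t$,
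\begin{equation}\label{dist}
\dist((x,y),Z)\le C|t|\qquad\text{for }(t,x,y)\in\tilde Z .
\end{equation}
Conversely $\{0\}\times Z\subset\tilde Z$, because $F(t)$ is strongly continuous.

\emph{Step 3.} Let $\Phi|_Z$ have the local maximum $0$ at $p_0$, with $d\Phi(p_0)=(\xi,\eta)$. By \eqref{dist}, $\Phi(p)\le C|t|$ for $(t,p)\in\tilde Z$ near $(0,p_0)$. Let $\sigma\ge0$ be the least number such that
\[
\Phi(p)\le(\sigma+o(1))|t|\qquad\text{as }(t,p)\to(0,p_0)\text{ in }\tilde Z .
\]
If $\sigma>0$, there are points $(t_k,p_k)\in\tilde Z$ tending to $(0,p_0)$ with $t_k>0$ and $\Phi(p_k)/t_k\to\sigma$. Lemma \ref{approx} applies to $\Phi-\sigma t$ at these points, with $\vr_k=t_k/2$. If $\sigma=0$, it applies to $\Phi$ with the constant sequence $(0,p_0)$. In both cases $(-\sigma,\xi,\eta)\in\cN(\tilde Z)$. By Step 1, $|\xi|_{a,2}=\sigma=|\eta|_{b,1}$ for some $a,b$. The asserted condition is closed, so it holds on all of $\cN(Z)$.
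\end{proof}

\section{Propagation of locality across a sphere}\label{s:loc}

We call $U$ \emph{geometric} on an open set $O\subset M_1$ if there are a diffeomorphism $\Psi$ of $O$ onto an open subset of $M_2$, and a smooth bundle isomorphism $J$ covering it, such that $Uf=(Jf)\circ\Psi^{-1}$ for all $f\in L^2(O)$. Being unitary, $U$ then also maps the orthogonal complement of $L^2(O)$ onto that of $L^2(\Psi(O))$.

\begin{prop}\label{local}
Assume {\rm(L)}, {\rm(I)} or {\rm(C)}. Suppose that $B_{2R}$ is a coordinate ball in each of $M_1$ and $M_2$, and that $U$ is geometric on $B_R$, with $\Psi$ the identity in these coordinates. Then $U$ is geometric on a neighborhood of $\overline B_R$.
\end{prop}

The proof takes up the rest of the section.

\subsection{Choice of frames and coordinates}\label{ss:norm}
Choose frames of $E_1,E_2$ over $B_{2R}$, and let $N$ be the common rank. In case (L) we take a real orthonormal frame of $E_1$, and in case (C) the standard frames. Fix $\chi\in C_c^\infty(B_{2R})$ with $\chi=1$ in $B_{3R/2}$.

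Define a smooth matrix function by $J(x)e=U(\chi e)(x)$ for $e\in\C^N$. In $B_R$ it is the given bundle map. Unitarity of $U$ bounds $J^{-1}$ in $B_R$, so $J$ is invertible near $\overline B_R$. We change the frame of $E_2$ there by $J$, after which $U(\chi e)=e$.

Next define the \emph{first moments}
\[
m_k(x)e=U(\chi y_ke)(x)-x_ke,\qquad k=1,\dots,n .
\]
They are smooth and vanish in $B_R$. So the functions $x_k+N^{-1}\re\tr m_k(x)$ are coordinates on $M_2$ near $\overline B_R$. We adopt them, keep the name $x$, and redefine $m_k$ accordingly. We now have a ball $B_{R+\delta_0}$, with $0<\delta_0<R/2$, which is a coordinate ball in both manifolds and on which
\begin{equation}\label{normalize}
U(\chi e)=e,\qquad \re\tr m_k=0 .
\end{equation}
Moreover $A_1=A_2$ in $B_R$, and $Uf=f$ in $B_R$ for every $f\in L^2(M_1)$. From now on, constants may depend on all these choices but not on the small parameter $\delta$.

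\subsection{The support of the kernel is thin}
Put $d(x)=\max(|x|-R,0)$ and $\nu(x)=x/|x|$.

\begin{lemma}\label{cone}
There are $C_0,\delta_1>0$ with the following property. If $(x,y)\in Z$ and one of $x,y$ lies in $\overline B_{R+\delta_1}$, then both lie in $B_{R+\delta_0/2}$, and $|x-y|\le C_0\min(d(x),d(y))$.
\end{lemma}

\begin{proof}
Let $z\in B_R$ and $\vr\le\delta_0/2$. Let $c_*,c^*$ be as in Lemma \ref{cones} for both systems on $B_{R+\delta_0/2}$. Suppose that $f\in C_c^\infty(M_1)$ vanishes in $B(z,\vr)$. By Lemma \ref{cones}(a), $\cos(t\sqrt{A_1})f$ vanishes near $(-\vr/c^*,\vr/c^*)\times\{z\}$. So does $\cos(t\sqrt{A_2})Uf$, because the two agree in $B_R$. By Lemma \ref{cones}(b), $Uf=0$ in $B(z,c_*\vr/c^*)$.

Hence $|y-z|\le(c^*/c_*)|x-z|$ whenever $(x,y)\in Z$ and $|x-z|$ is small. The same argument for $U^*$ exchanges $x$ and $y$. Let $z$ tend to the point of $\overline B_R$ nearest to $x$, or to $y$.
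\end{proof}

For $0<\delta\le\delta_1$ we define the thickness of $Z$ and the difference of the wave metrics by
\begin{align*}
r(\delta)&=\sup\{|x-y|:(x,y)\in Z,\ x\in\overline B_{R+\delta}\text{ or }y\in\overline B_{R+\delta}\},\\
\beta(\delta)&=\max\{|\ell_{a,2}(x,\xi)-\ell_{a,1}(x,\xi)|:x\in\overline B_{R+\delta},\ |\xi|=1,\ a\in\{S,P\}\}.
\end{align*}
Both are nondecreasing and tend to $0$ with $\delta$. The next lemma excludes the mixed conormals.

\begin{lemma}\label{thin}
We have $r(\delta)=o(\delta)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Fix $x_0\in\p B_R$ and write $\nu=\nu(x_0)$. At $x_0$ the two systems have the same norms $|\cdot|_S<|\cdot|_P$. Let $\mathcal K\subset\R^n$ consist of $0$ and all limits of $(x-y)/d(y)$ along sequences in $Z$ with $d(y)>0$ and $y\to x_0$. By Lemma \ref{cone}, $\mathcal K$ is compact and $d(x),d(y)$ are comparable on $Z$. Since $\p B_R$ is compact, it suffices to prove that $\mathcal K=\{0\}$.

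Put
\[
H(\theta)=\max_{e\in\mathcal K}\theta\cdot e\ge0,\qquad \Theta(\theta)=\theta+H(\theta)\nu .
\]
Along the above sequences $|x|\ge R$, so $e\cdot\nu\ge-1$ on $\mathcal K$. Consequently
\begin{equation}\label{slope}
H(-\nu)\le1,\qquad H(\theta+t\nu)\ge H(\theta)-t\quad\text{for }t\ge0 .
\end{equation}
We claim that for every $\theta\neq0$,
\begin{equation}\label{rel}
|\theta|_a=|\Theta(\theta)|_b\qquad\text{for some }a,b .
\end{equation}
This is trivial if $H(\theta)=0$. Otherwise choose a sequence $(x_k,y_k)$ as above with $\theta\cdot(x_k-y_k)/d(y_k)\to H(\theta)$. Lemma \ref{approx} applies to the function $\theta\cdot(x-y)-H(\theta)(|y|-R)$, with $\vr_k=d(y_k)/2$. It shows that $(x_0,x_0;\theta,-\Theta(\theta))\in\cN(Z)$. Now \eqref{rel} follows from Proposition \ref{normal}.

Consider three closed subsets of $\R^n\setminus\{0\}$:
\[
X_0=\{H=0\},\qquad X_+=\{|\Theta|_S=|\theta|_P\},\qquad X_-=\{|\Theta|_P=|\theta|_S\}.
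\]
They are disjoint, because $|\Theta|_S-|\theta|_S$ is zero on $X_0$, positive on $X_+$ and negative on $X_-$.

They also cover $\R^n\setminus\{0\}$. Indeed, on the open complement of their union we have $H>0$, and \eqref{rel} holds with $a=b$. So at each of its points $H(\theta)=-2\langle\theta,\nu\rangle_a/|\nu|_a^2$ for one of the two values of $a$. If this complement were nonempty, $H$ would equal one of these two linear functions on an open set. Their derivative in the direction $\nu$ is $-2$, which contradicts \eqref{slope}.

Since $n\ge2$, the set $\R^n\setminus\{0\}$ is connected, so it equals one of the three sets. We have $\Theta(\nu)=(1+H(\nu))\nu$, so $\nu\notin X_-$. We have $\Theta(-\nu)=-(1-H(-\nu))\nu$ with $0\le H(-\nu)\le1$, so $-\nu\notin X_+$. Therefore $H\equiv0$, that is, $\mathcal K=\{0\}$.
\end{proof}

\begin{lemma}\label{sweep}
There are $C,C_2$ such that for all small $\delta$,
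\[
r\big(\delta-C_2r(\delta)\big)\le C\delta\big(\beta(\delta)+r(\delta)\big).
\]
\end{lemma}

\begin{proof}
Write $r=r(\delta)$ and $\beta=\beta(\delta)$. We may assume $r>0$. Let $\psi(x)=\pm|x-z|$ with $|z|\le\ve_0$. Consider $(x,y)\in Z$ with $R\le|y|\le R+\delta$, and put $\theta=d\psi(y)$. If $\ve_0$ and $\ve_1$ are small, then $\theta$ is close to $\pm\nu(y)$, and for $0\le t\le\ve_1$,
\[
ct\le\big||\theta+t\nu(y)|_{a,1}-|\theta|_{a,1}\big|\le Ct,\qquad
\big||d\psi(x)|_{a,2}-|\theta|_{a,1}\big|\le C(\beta+r).
\]
Also $|\theta|_{P,1}-|\theta|_{S,1}$ is bounded below by a positive constant. So we can fix $C_1$ large and $\ve_1$ small in such a way that
\begin{equation}\label{nonchar}
|d\psi(x)|_{a,2}\ne|\theta+t\nu(y)|_{b,1}\quad\text{for all }a,b,\qquad\text{if }C_1(\beta+r)\le t\le\ve_1 .
\end{equation}

Put $\delta'=\delta-2r/\ve_1$. For small $\delta$ we have $C_1(\beta+r)\le\ve_1$, and $\delta'>\delta/2$ by Lemma \ref{thin}. Choose a smooth function $h$ on $[0,\delta]$ with
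\[
C_1(\beta+r)\le h'\le\ve_1,\qquad h(t)=C_1(\beta+r)t\ \text{ for }t\le\delta',\qquad h(\delta)\ge r .
\]
Consider $\Phi=\psi(x)-\psi(y)-h(|y|-R)$ on the compact set $Z\cap\{R\le|y|\le R+\delta\}$. Where $|y|=R$ we have $x=y$, so $\Phi=0$. Where $|y|=R+\delta$ we have $\Phi\le r-h(\delta)\le0$. By \eqref{nonchar} and Proposition \ref{normal}, there is no local maximum in between. Hence $\Phi\le0$.

Using both signs in $\psi$, we obtain
\[
\big||x-z|^2-|y-z|^2\big|\le C\delta(\beta+r)\qquad\text{for }(x,y)\in Z,\ |y|\le R+\delta',\ |z|\le\ve_0 .
\]
Subtracting the cases $z=0$ and $z=\ve_0(x-y)/|x-y|$ gives $|x-y|\le C\delta(\beta+r)$. Finally, if $(x,y)\in Z$ and $|x|\le R+\delta'-r$, then $|y|\le R+\delta'$. So the lemma holds with $C_2=1+2/\ve_1$.
\end{proof}

\subsection{Moments of the kernel}
Let $Y=\sum_km_k\p_k$. For $f\in C^\infty(B_{2R};\C^N)$ put
\[
\cR f=U(\chi f)-f-Yf .
\]
This is a smooth function on $\overline B_{R+\delta_1}$ that does not depend on $\delta$. It vanishes when $f$ is affine, by \eqref{normalize} and the definition of $m_k$.

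\begin{lemma}\label{moments}
For small $\delta$,
\[
\|m_k\|_{L^2(B_{R+\delta})}\le Cr(\delta),\qquad \|\cR f\|_{L^2(B_{R+\delta})}\le C_f\,r(\delta)^2 .
\]
\end{lemma}

\begin{proof}
Let $r>r(\delta)$ be small. Take a grid of cubes of diameter $r$. For a cube with center $x_0$ that meets $B_{R+\delta}$, let $D$ be the intersection and put $D^*=B(x_0,3r)$. By the definition of $r(\delta)$, we have $U(\chi f)=U(\mathbf 1_{D^*}f)$ in $D$. Since $U$ is bounded on $L^2$,
\[
\|U(\chi f)\|_{L^2(D)}\le Cr^{n/2}\sup_{D^*}|f| .
\]
Taking $f=(y-x_0)_ke$ gives $\|m_k\|_{L^2(D)}\le Cr^{1+n/2}$. For general $f$, let $p$ be its first order Taylor polynomial at $x_0$. Then $\cR f=\cR(f-p)$, while $|f-p|\le Cr^2$ and $|\nabla(f-p)|\le Cr$ in $D^*$. Hence $\|\cR f\|_{L^2(D)}\le Cr^{2+n/2}$. Sum the squares over the $O(r^{-n})$ cubes and let $r\downarrow r(\delta)$.
\end{proof}

For a fixed function $F$ that is smooth near $\overline B_R$, we write $F\prec r^\gamma$ if, for every $l\ge0$ and $0<\eta<\gamma$,
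\[
\|F\|_{C^l(\overline B_{R+\delta})}\le C_{l,\eta}\,r(\delta)^{\gamma-\eta}\qquad\text{for all small }\delta .
\]
All derivatives of $F$ are bounded, and the Gagliardo--Nirenberg inequalities hold uniformly on the balls $B_{R+\delta}$. So it is enough to have these bounds in the $L^2$ norm or in the sup norm. We use the same notation for the coefficients of a differential operator, and for smooth homogeneous functions of $(x,\xi)$ restricted to $|\xi|=1$. Lemma \ref{moments} says that
\[
Y\prec r,\qquad \cR f\prec r^2 .
\]

By Lemma \ref{cone}, $U([A_1,\chi]f)$ vanishes in $B_{R+\delta_1}$. Thus $A_2U(\chi f)=U(\chi A_1f)$ there, and
\[
\big(A_2(I+Y)-(I+Y)A_1\big)f=\cR A_1f-A_2\cR f\prec r^2 .
\]
The operator on the left has order three, so its coefficients are determined by its action on the monomials of degree at most three. Hence these coefficients are $\prec r^2$. It follows that $A_2-A_1\prec r$, and then that
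\begin{equation}\label{linear}
A_2-A_1+[A_1,Y]\prec r^2 .
\end{equation}

In the rest of the section $\sA,\ell_a,\Pi_a$ refer to the first system. Put
\[
m(x,\xi)=\sum_km_k(x)\xi_k,\qquad v_a=N_a^{-1}\re\tr(\Pi_am).
\]
By \eqref{normalize},
\begin{equation}\label{sum}
N_Sv_S+N_Pv_P=0 .
\end{equation}
For matrix functions we write $\{F,G\}=\sum_k(\p_{\xi_k}F\,\p_{x_k}G-\p_{\xi_k}G\,\p_{x_k}F)$, with the factors in this order.

\begin{lemma}\label{trace}
For $a\in\{S,P\}$ we have $[\Pi_a,m]\prec r^2$ and
\begin{equation}\label{variation}
\ell_{a,2}-\ell_{a,1}+\{\ell_a,v_a\}\prec r^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $A_1=-\sA(x,\p)+\mathsf B(x,\p)+\mathsf C(x)$, with $\mathsf B$ linear in $\p$. The terms of order three and two in \eqref{linear} give
\begin{equation}\label{orders}
[\sA,m]\prec r^2,\qquad \sA_2-\sA+\{\sA,m\}-[\mathsf B,m]\prec r^2 .
\end{equation}
Let $b\neq a$ and $\Pi=\Pi_a$, so that $\sA=\ell_aI+(\ell_b-\ell_a)(I-\Pi)$. The first relation in \eqref{orders} gives $[\Pi,m]\prec r^2$. Thus we may replace $m$ in the second one by $\tilde m=\Pi m\Pi+(I-\Pi)m(I-\Pi)$, which commutes with $\Pi$. Note that $\tr(\Pi[\mathsf B,\tilde m])=0$. We claim that
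\begin{equation}\label{traceid}
\tr(\Pi\{\sA,\tilde m\})=\{\ell_a,\tr(\Pi\tilde m)\}.
\end{equation}

Every first derivative of $\Pi$ is off-diagonal with respect to $\Pi$, so its product with $\tilde m$ has trace zero. Hence the term $\ell_aI$ of $\sA$ contributes exactly the right side of \eqref{traceid}. In the other term of $\sA$, derivatives that fall on $\ell_b-\ell_a$ contribute nothing, because $\Pi(I-\Pi)=0$. It remains to show that $\tr(\Pi\{\Pi,\tilde m\})=0$. Denote $\p_{\xi_k}$ by a prime and $\p_{x_k}$ by a dot. Differentiating $[\Pi,\tilde m]=0$, we get
\[
(I-\Pi)\dot{\tilde m}\Pi=-(I-\Pi)[\tilde m,\dot\Pi]\Pi,\qquad \Pi\tilde m'(I-\Pi)=\Pi[\tilde m,\Pi'](I-\Pi).
\]
Since $\Pi'$ and $\dot\Pi$ are off-diagonal, it follows that
\[
\tr\Pi(\Pi'\dot{\tilde m}-\tilde m'\dot\Pi)=-\tr\Pi\big(\Pi'[\tilde m,\dot\Pi]+[\tilde m,\Pi']\dot\Pi\big)=-\tr\Pi[\tilde m,\Pi'\dot\Pi]=0 .
\]
This proves \eqref{traceid}.

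Finally, $N_a\ell_{a,j}$ is the trace of $(2\pi i)^{-1}\oint z(z-\sA_j)^{-1}dz$, taken over a small circle around $\ell_a$. This is a smooth function of the matrix $\sA_j$, and its differential at $\sA$ is $\tr(\Pi\,\cdot)$. As $\sA_2-\sA\prec r$, we obtain
\[
N_a(\ell_{a,2}-\ell_{a,1})-\tr\Pi(\sA_2-\sA)\prec r^2 .
\]
Combine this with \eqref{orders} and \eqref{traceid}, and take real parts.
\end{proof}

Formula \eqref{variation} says that, to first order, each wave metric is moved by its own flow. The normalization \eqref{sum} removes a common flow. The hypotheses (L), (I), (C) are used only in the next lemma, to show that the two flows agree.

\begin{lemma}\label{rigid}
Under {\rm(L)}, {\rm(I)} or {\rm(C)} there is $\gamma>1$ such that $v_S,v_P\prec r^\gamma$. Consequently $\beta(\delta)\le Cr(\delta)$ for small $\delta$.
\end{lemma}

\begin{proof}
The second assertion follows from the first and \eqref{variation}. By \eqref{sum}, it suffices to estimate one of $v_S$, $v_P$ and $w=v_P-v_S$.

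\emph{Case} (L). Identify $\xi$ with the components of $\xi^\sharp$ in the orthonormal frame. One of the projections $\Pi_a$ is then $\Pi=\xi\xi^T/|\xi|^2$. Let $\mathsf m:\R^n\to\C^{n\times n}$ be a linear map such that $\mathsf m(\xi)$ commutes with $\Pi(\xi)$ for all $\xi\neq0$. For orthonormal $\xi,\omega$ we have
\[
\omega^T\mathsf m(\xi)\xi=0,\qquad \omega^T\mathsf m(\omega)\xi=0 .
\]
Differentiate the first identity along the rotation $\dot\xi=\omega$, $\dot\omega=-\xi$, and use the second. This gives $\omega^T\mathsf m(\xi)\omega=\xi^T\mathsf m(\xi)\xi$. Summing over an orthonormal basis, we find $\tr\mathsf m=n\tr(\Pi\mathsf m)$.

Linear maps $\mathsf m$ form a finite dimensional space. Hence every such map satisfies
\[
\max_{|\xi|=1}|\tr\mathsf m-n\tr(\Pi\mathsf m)|\le C\max_{|\xi|=1}|[\Pi,\mathsf m]| .
\]
Apply this to $m(x,\cdot)$. Since $\re\tr m=0$ and $[\Pi,m]\prec r^2$, we get $\re\tr(\Pi m)\prec r^2$.

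\emph{Case} (I). Write $\ell_{P,j}=\kappa_j(x)\ell_{S,j}$ and $f=\kappa_2/\kappa_1-1$. By \eqref{variation}, $\ell_{a,2}-\ell_{a,1}\prec r$, and so $f\prec r$. Hence
\[
\frac{\ell_{P,2}}{\ell_{P,1}}-\frac{\ell_{S,2}}{\ell_{S,1}}-f=\Big(\frac{\ell_{S,2}}{\ell_{S,1}}-1\Big)f\prec r^2 .
\]
Together with \eqref{variation} and the identity $v_P=(N_S/N)w$, this gives
\begin{equation}\label{ck}
\{\log\ell_S,w\}+\frac{N_S}N\{\log\kappa_1,w\}+f(x)\prec r^2 .
\end{equation}
Let $e_1,\dots,e_n$ be an orthonormal frame for $g_{S,1}$, and use the fiber coordinates $\xi_k=\xi(e_k)$. The matrix $\ell_S\Pi_a$ is quadratic in $\xi$. So $w(x,\cdot)$ lies in the finite dimensional space $\mathcal E$ of cubic forms restricted to the unit sphere.

The terms of \eqref{ck} that differentiate $w$ in $x$ are $2\sum_k\xi_ke_k(w)$. The others act on $w(x,\cdot)$ by a linear map $\mathsf L(x)$, smooth in $x$, with values in a fixed finite dimensional space of polynomials on the sphere. We work modulo functions that are constant on the sphere, which removes $f$. Then \eqref{ck} becomes
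\[
\mathsf T(e)w+\mathsf L(x)w\prec r^2,\qquad\text{where }\ \mathsf T(\zeta)w=2(\zeta\cdot\xi)w\ \text{ modulo constants}.
\]
The map $\mathsf T(\zeta)$ is injective on $\mathcal E$ for every $\zeta\in\C^n\setminus\{0\}$. Indeed, suppose that $(\zeta\cdot\xi)w$ is constant on the sphere. As $n\ge3$, the function $\zeta\cdot\xi$ has a real zero there, so the constant is $0$, and then $w=0$.

We now use a standard fact about such symbols, cf.\ \cite{Sm}. The Nullstellensatz, applied to the maximal minors of $\mathsf T$, and Cramer's rule give an integer $l$ such that
\[
\zeta^\alpha I=\mathsf T_\alpha(\zeta)\mathsf T(\zeta)\qquad\text{for }|\alpha|=l,
\]
where the $\mathsf T_\alpha$ are homogeneous polynomial matrices of degree $l-1$. Applying $\mathsf T_\alpha(e)$ to the equation for $w$, we get
\[
|\nabla_x^lw|\le C\sum_{i<l}|\nabla_x^iw|+C_\eta r(\delta)^{2-\eta}\qquad\text{in }B_{R+\delta}.
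\]
Since $w=0$ in $B_R$, Gronwall's inequality along radii gives $w\prec r^2$.

\emph{Case} (C). Here the $\Pi_a$ are constant, so the off-diagonal entries of $Y$ are $\prec r^2$. Let $Y_S,Y_P$ be its diagonal entries, with symbols $m_S,m_P$. By \eqref{linear},
\begin{equation}\label{off}
(A_2)_{SP}-q_1+q_1Y_P-Y_Sq_1\prec r^2,
\end{equation}
and similarly for the other off-diagonal entry. In particular $(\sA_2)_{ab}\prec r^2$ for $a\ne b$.

Recall that the frame of $E_2$ was changed by $J$ in Subsection \ref{ss:norm}. The matrix $J$ is diagonal on $\overline B_R$, since it intertwines the principal symbols there. So near $\overline B_R$ we can write $J=J_0(I+K)$, with $J_0$ diagonal and $K$ off-diagonal. Then $A^\sharp=(I+K)A_2(I+K)^{-1}$ is the original second operator conjugated by $J_0$. Its off-diagonal entries therefore have order zero. Comparing principal symbols in $A^\sharp(I+K)=(I+K)A_2$, we find
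\[
K_{ab}\big(\ell_{a,2}-(\sA_2)_{bb}\big)=(\sA_2)_{ab}\qquad(a\ne b).
\]
The factor in parentheses is bounded away from zero near $\overline B_R$. Hence $K\prec r^2$, and so $A_2-A^\sharp\prec r^2$. The first order terms of \eqref{off} now give $q_1(m_P-m_S)\prec r^2$. Thus $|q_1||w|\le C_\eta r(\delta)^{2-\eta}$ in $B_{R+\delta}$.

Since $q_1$ has no zero of infinite order, Taylor's formula and compactness give $k\ge1$ and $c>0$ such that $\max|q_1|\ge ch^k$ on every closed ball of small radius $h$ in $\overline B_{R+\delta_1}$. Each point of $\overline B_{R+\delta}$ lies in such a ball contained in $\overline B_{R+\delta}$. As $w\prec r$, we obtain
\[
|w|\le C_\eta\big(h^{-k}r(\delta)^{2-\eta}+h\,r(\delta)^{1-\eta}\big)\qquad\text{in }B_{R+\delta}.
\]
If $r(\delta)=0$, then $w=0$ in $B_{R+\delta}$ by Lemma \ref{moments}. Otherwise take $h=r(\delta)^{1/(k+1)}$. This proves that $w\prec r^{1+1/(k+1)}$.
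\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
By Lemmas \ref{sweep} and \ref{rigid},
\[
r\big(\delta-C_2r(\delta)\big)\le C\delta\,r(\delta)\le\tfrac12r(\delta)\qquad\text{for all small }\delta .
\]
By Lemma \ref{thin} we can fix such a $\delta$ with $4C_2r(\delta)\le\delta$. Define $t_0=\delta$ and $t_{i+1}=t_i-C_2r(t_i)$. By induction, $r(t_i)\le2^{-i}r(\delta)$ and $t_i\ge\delta-2C_2r(\delta)\ge\delta/2$. Since $r$ is nondecreasing, $r(\delta/2)=0$.

Let $f\in C_c^\infty(B_{R+\delta/2})$. Then $Uf$ is supported in $\supp f$. By Lemma \ref{moments}, $Y$ and $\cR f$ vanish in $B_{R+\delta/2}$. So $Uf=f$ in our frames and coordinates, and $U$ is geometric on $B_{R+\delta/2}$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{frac}}\label{s:pf}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G\supset W$ be the union of all open sets on which $U$ is geometric. The local pairs $(\Psi,J)$ are determined by $U$, so they fit together. The resulting map $\Psi:G\to M_2$ is injective, because $U$ preserves orthogonality. Hence $U$ is geometric on $G$. Since $UA_1=A_2U$, the map $\Psi$ is an isometry for $g_S$ and for $g_P$. Below, distances refer to $g_P$.

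Suppose that $G\ne M_1$. Follow a smooth path from $W$ to its first point $y_*\notin G$. As $y_0$ tends to $y_*$ along the path, $\Psi(y_0)$ converges, because $M_2$ is complete. So the injectivity radii at $y_0$ and $\Psi(y_0)$ stay bounded below, while $R=\dist(y_0,M_1\setminus G)$ tends to $0$. Fix $y_0$ such that both radii exceed $2R$. Use normal coordinates at $y_0$ and $\Psi(y_0)$, matched by $d\Psi(y_0)$. In these coordinates $\Psi$ is the identity on $B_R$. Proposition \ref{local} gives $\overline B_R\subset G$, which contradicts the definition of $R$.

Thus $G=M_1$. A local isometry from a complete manifold into a connected one is surjective, so $\Psi$ is a diffeomorphism onto $M_2$.
\end{proof}

\begin{rmrk}\label{sharp}
Let $A$ have the form in (C), with $q=0$ on a nonempty open set $O$ disjoint from $W$. Take a diffeomorphism different from the identity, $C^1$-close to it and supported in $O$. Let $U_P$ be the unitary operator that it induces on functions, and put $U=\operatorname{diag}(I,U_P)$. Then $UAU^{-1}$ is a system of the same form, with the same $q$ and the same data \eqref{data}. The two systems are not equivalent, because the intertwiner of Lemma \ref{unitary} is unique and this $U$ is not geometric.
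\end{rmrk}

\begin{proof}[Proof of Corollary \ref{corlame}]
By \eqref{convex}, $\lambda_j+\mu_j>0$ and $A_j\ge0$, so Theorem \ref{main} applies under (L). Pull the second system back by $\Psi$. The shear metrics $\rho_jg_j/\mu_j$ then coincide, so $g_2=e^{2\omega}g$ with $g=g_1$. The map $J$ preserves each pressure polarization $\C\xi^\sharp$, so it is multiplication by a function $\vf$. The construction of $U$ shows that $U$ commutes with complex conjugation. Hence $\vf$ is real, and it is positive because $\vf=1$ in $W$.

Let $K_j=\lambda_j+2\mu_j/n>0$, and denote trace-free parts by a circle. The energy of a real vector field is
\[
\mathcal Q_j(u)=\int\big(2\mu_j|\Def^\circ u|^2+K_j(\Div u)^2\big)dV_{g_j},
\]
computed in the metric $g_j$. The quantity $|\Def^\circ u|$ is conformally invariant. Put $\alpha=d\log\vf$ and $\vartheta=\alpha+n\,d\omega$, and use $g$ to identify vectors and covectors. In terms of $g$,
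\[
\mathcal Q_2(\vf u)=\int\Big(2\mu_2|\Def^\circ u+(\alpha\odot u)^\circ|^2+K_2(\Div u+\vartheta\cdot u)^2\Big)\vf^2e^{n\omega}dV_g,
\]
where $\odot$ is the symmetrized product. This equals $\mathcal Q_1(u)$ for all test fields $u$. Comparing principal parts gives $\mu_2\vf^2e^{n\omega}=\mu_1$ and $K_2\vf^2e^{n\omega}=K_1$.

To treat the remaining terms we use
\[
4\Def^\circ u(u,\alpha)=2\nabla_uu\cdot\alpha+\nabla_\alpha|u|^2-\tfrac4n(\Div u)(\alpha\cdot u)
\]
and integrate the first two terms by parts. We obtain
\[
\int\Big((\Div u)\,(\varpi\cdot u)+\Xi(u,u)\Big)dV_g=0,
\]
where $\Xi$ is a symmetric tensor and, locally uniformly,
\[
\varpi=2K_1\vartheta-\big(2+\tfrac4n\big)\mu_1\alpha,\qquad \Xi=-2\mu_1\nabla\alpha-\mu_1(\Div\alpha)g+O(|\alpha|+|\vartheta|).
\]
The Euler--Lagrange operator of this form must vanish. Its first order symbol is $\varpi\otimes\xi-\xi\otimes\varpi$, so $\varpi=0$, and then $\Xi=0$. The first equation gives $|\vartheta|\le C|\alpha|$. The trace of the second gives $|\Div\alpha|\le C|\alpha|$, and then the second equation itself gives $|\nabla\alpha|\le C|\alpha|$.

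Since $\alpha=0$ in $W$, Gronwall's inequality shows that $\alpha=\vartheta=0$ everywhere. So $\vf=1$ and $\omega=0$, whence $\mu_1=\mu_2$ and $\lambda_1=\lambda_2$. Unitarity of $U$ gives $\rho_1=\rho_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frac}]
\emph{Step 1: The heat kernel.} By Lemma \ref{compare}, for every $f$ and a.e.\ $t\in(0,T)$,
\begin{equation}\label{heq}
e^{-\tau A_1}u_1^f(t)=e^{-\tau A_2}u_2^f(t)\quad\text{in }W\text{ for all }\tau>0 .
\end{equation}
Take $f(t)=\chi(t/\ve)h$, where $h\in C_c^\infty(W)$, $\chi\in C_c^\infty(0,1)$ and $\int\chi=1$. Since $h=0$ in $\Om_j$,
\[
\|e^{-\tau A_j}h\|_{L^2(\Om_j)}\le\|e^{-\tau A_j}h-h\|\le C\tau .
\]
So \eqref{bal} gives $\|\Hb_j^sf(t)\|_{L^2(\Om_j)}\le C\ve^{1-s}$ for $0<t<\ve$. By \eqref{sol} and causality, $u_j^f-f$ has norm $O(\ve^{3/2-s})$ in $L^2(M_j\times(0,\ve))$. Therefore
\[
\frac1\ve\int_0^\ve u_j^f(t)\,dt\longrightarrow h\qquad\text{in }L^2(M_j)\text{ as }\ve\to0 .
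\]
Averaging \eqref{heq} over $(0,\ve)$ and passing to the limit gives \eqref{data}. By Theorem \ref{main} the systems are equivalent. In the Lam\'e case Corollary \ref{corlame} applies.

\emph{Step 2: The domain and the potential.} Identify the two systems by means of the equivalence. Then \eqref{heq} and Lemma \ref{cyclic} give $u_1^f=u_2^f$ for every $f$. By Lemma \ref{runge}, the closure of the set of sections $u_j^f-f$ is $L^2(\Om_j\times(0,T))$. So $\Om_1=\Om_2$ up to a null set. Subtracting the two equations \eqref{ext} in $(\Om_1\cap\Om_2)\times(0,T)$, we find $(V_1-V_2)u_1^f=0$ there for all $f$. Another application of Lemma \ref{runge} gives $V_1=V_2$ almost everywhere.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} A. Banerjee and S. Senapati, \emph{Extension problem for the fractional parabolic Lam\'e operator and unique continuation}, arXiv:2208.11598.

\bibitem{BS2} A. Banerjee and S. Senapati, \emph{The Calder\'on problem for space-time fractional parabolic operators with variable coefficients}, arXiv:2205.12509.

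\bibitem{Be} M. I. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR \textbf{297} (1987), 524--527.

\bibitem{BBI} M. I. Belishev, A. S. Blagovestchenskii and S. A. Ivanov, \emph{The two-velocity dynamical system: boundary control of waves and inverse problems}, Wave Motion \textbf{25} (1997), 83--107.

\bibitem{BK} M. I. Belishev and Y. V. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations \textbf{17} (1992), 767--804.

\bibitem{BL} M. I. Belishev and I. Lasiecka, \emph{The dynamical Lam\'e system: regularity of solutions, boundary controllability and boundary data continuation}, ESAIM Control Optim. Calc. Var. \textbf{8} (2002), 143--167.

\bibitem{Bel} M. Bellassoued, \emph{Unicit\'e et contr\^ole pour le syst\`eme de Lam\'e}, ESAIM Control Optim. Calc. Var. \textbf{6} (2001), 561--592.

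\bibitem{BKL} R. Bosi, Y. Kurylev and M. Lassas, \emph{Stability of the unique continuation for the wave operator via Tataru inequality: the local case}, J. Anal. Math. \textbf{134} (2018), 157--199.

\bibitem{HLLO} M. V. de Hoop, M. Lassas, J. Lu and L. Oksanen, \emph{Quantitative unique continuation for the elasticity system with application to the kinematic inverse rupture problem}, arXiv:2203.13690.

\bibitem{DDDZ} H. Diao, Y. Dong, U. Durdiev and W. Zhou, \emph{Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity}, arXiv:2611.07642.

\bibitem{DD} H. Diao and U. Durdiev, \emph{Unique determination of the Lam\'e parameters in three dimensions}, arXiv:2610.14741.

\bibitem{EINT} M. Eller, V. Isakov, G. Nakamura and D. Tataru, \emph{Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems}, Coll\`ege de France Seminar, Vol. XIV, North-Holland, 2002, 329--349.

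\bibitem{FGKU} A. Feizmohammadi, T. Ghosh, K. Krupchyk and G. Uhlmann, \emph{Fractional anisotropic Calder\'on problem on closed Riemannian manifolds}, J. Differential Geom. \textbf{131} (2025).

\bibitem{FKU} A. Feizmohammadi, K. Krupchyk and G. Uhlmann, \emph{Fractional Calder\'on problem with a potential}, arXiv:2610.06766.

\bibitem{GSU} T. Ghosh, M. Salo and G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE \textbf{13} (2020), 455--475.

\bibitem{HU} S. Hansen and G. Uhlmann, \emph{Propagation of polarization in elastodynamics with residual stress and travel times}, Math. Ann. \textbf{326} (2003), 563--587.

\bibitem{HLOS} T. Helin, M. Lassas, L. Oksanen and T. Saksala, \emph{Correlation based passive imaging with a white noise source}, J. Math. Pures Appl. \textbf{116} (2018), 132--160.

\bibitem{H1} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

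\bibitem{H2} L. H\"ormander, \emph{On the uniqueness of the Cauchy problem under partial analyticity assumptions}, Geometrical Optics and Related Topics (Cortona, 1996), Birkh\"auser, 1997, 179--219.

\bibitem{KLS} Y. Kurylev, M. Lassas and E. Somersalo, \emph{Maxwell's equations with a polarization independent wave velocity: direct and inverse problems}, J. Math. Pures Appl. \textbf{86} (2006), 237--270.

\bibitem{KOP} Y. Kurylev, L. Oksanen and G. P. Paternain, \emph{Inverse problems for the connection Laplacian}, J. Differential Geom. \textbf{110} (2018), 457--494.

\bibitem{LLR} R.-Y. Lai, Y.-H. Lin and A. R\"uland, \emph{The Calder\'on problem for a space-time fractional parabolic equation}, SIAM J. Math. Anal. \textbf{52} (2020), 2655--2688.

\bibitem{LLU} C.-L. Lin, Y.-H. Lin and G. Uhlmann, \emph{The Calder\'on problem for nonlocal parabolic operators}, arXiv:2209.11157.

\bibitem{OA1} OpenAI, \emph{Global uniqueness for the smooth isotropic elasticity inverse problem}, preprint, 2026, github.com/openai/math.

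\bibitem{OA2} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem{Ra} L. Rachele, \emph{An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior}, J. Differential Equations \textbf{162} (2000), 300--325.

\bibitem{Sm} K. T. Smith, \emph{Formulas to represent functions by their derivatives}, Math. Ann. \textbf{188} (1970), 53--77.

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Local recovery of the compressional and shear speeds from the hyperbolic DN map}, Inverse Problems \textbf{34} (2018), 014003.

\bibitem{Ta} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995), 855--884.

\bibitem{We} N. Weck, \emph{Unique continuation for systems with Lam\'e principal part}, Math. Methods Appl. Sci. \textbf{24} (2001), 595--605.

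\bibitem{Yi} Y. Yi, \emph{Leakage detection, collision relation, and self-adjoint cancellation in multi-velocity systems}, arXiv:2606.25218.

\end{thebibliography}

\end{document}
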